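\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\sO}{\mathcal O}
\newcommand{\sW}{\mathcal W}
\newcommand{\sS}{\mathcal S}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Wel}{Wel}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conf}{Conf}
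\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\setcounter{tocdepth}{1}

\title[Algebraic Welschinger invariants and the Picard group]{Algebraic Welschinger invariants depend only on the Galois action on the Picard group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a geometrically rational surface over a field of any characteristic. We prove that Levine's quadratic count of the rational curves in a class $D$ through a reduced $0$-cycle, whenever these curves are nodal, depends only on $D$, the \'etale algebra of the $0$-cycle and the Galois action on the geometric Picard group. No $\A^1$-connectedness or rationality over the base field is assumed. For del Pezzo surfaces of every degree, rational or not, we determine the count from the real Welschinger numbers.
\end{abstract}
\maketitle
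\tableofcontents

\section*{Introduction}

Welschinger \cite{Wel} counted the real rational curves through a real configuration of points on a surface, with a sign for each solitary node, and showed that the total is invariant under deformation. Levine \cite{Lev} replaced the sign by a quadratic form. Given a del Pezzo surface $S$ over a field $k$ of characteristic $\neq2,3$, a divisor class $D$ and a reduced $0$-cycle $\fd$ of degree $r=-K_S\cdot D-1$, he obtains an element $\Wel_{S,D}(\fd)$ of $\GW(k)$. His main theorem says that this element depends only on the $\A^1$-connected component of $\fd$ in the space $\Sym^r(S)^0$ of reduced $0$-cycles. If $S$ is not rational over $k$, then $0$-cycles with the same residue fields can lie in different components, and the theorem does not compare them.

Kass, Levine, Solomon and Wickelgren \cite{KLSW} realized the count as a degree, under some restrictions on $K_S^2$ and $r$. They show that it depends only on the residue fields when $S$ is $\A^1$-connected; in general their invariant is a section of the Grothendieck--Witt sheaf on a sheaf of $\A^1$-connected components. Brugall\'e and Wickelgren \cite{BW} proved a quadratic Abramovich--Bertram formula and suggested that a stronger invariance should hold, as Brugall\'e \cite{Bru} had shown over $\R$. Brugall\'e, Rau and Wickelgren \cite{BRW} conjectured a formula in terms of real Welschinger numbers for $k$-rational surfaces, and proved it for $k$-rational del Pezzo surfaces of degree at least $6$.

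Our main result, Theorem~\ref{thm:main}, is this stronger invariance. Let $S$ and $S'$ be geometrically rational surfaces over any field, with the same Galois action on their geometric Picard groups. Then
\[
\Wel_{S,D}(\fd)=\Wel_{S',D}(\fd')\qquad\text{if }\fd\cong\fd'\text{ as $k$-schemes},
\]
provided the curves being counted are nodal. The theorem covers minimal del Pezzo surfaces of degree $1,2,3,4$, conic bundles with any number of singular fibers, and characteristics $2$ and $3$. For every del Pezzo surface we go on to determine the count from real Welschinger numbers (Theorem~\ref{thm:formula}), which extends the formula of \cite{BRW} to irrational surfaces. We do not study when the curves are nodal; this can fail for all $\fd$ on special surfaces.

The difficulty is that points cannot be moved along rational curves in $S$. We move them off $S$ instead. We realize a minimal model of $S$ as a half-anticanonical divisor in a compactification of $\A^3$. A weighted sum of the counts on $S$, over all classes with the same image in the threefold, is then an Euler number that makes sense for points of $\A^3$, and so is constant. All but one of the classes in the sum are defined over fields where the Picard rank of $S$ is larger, and induction isolates the remaining one. To move the surface, we compute the residue of the count along the discriminant and argue as in Serre's theory of Witt invariants \cite{GMS}.

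Over $\R$, weighted sums of this kind were studied by Finashin and Kharlamov; see \cite{FK} and the references there. Orienting moduli spaces by Pin structures is an idea of Solomon \cite{Sol}. Our degree is the cohomology of the symmetrized virtual structure sheaf of \cite{NO}, with a duality pairing as in \cite{BaW}.

Sections 1 and 2 introduce generic surfaces and a virtual form of the count. The main theorem is stated in \S3 and is deduced there from the results of \S\S4--6. The formula for del Pezzo surfaces occupies \S7.

Surfaces are projective and geometrically rational, and smooth unless we say otherwise. A bar denotes extension to an algebraic closure. We write $W$ for the Witt ring and $\sW$ for its Zariski sheaf, and use the following standard facts in characteristic zero. On a regular scheme, the sections of $\sW$ are the classes over the function field that are unramified in codimension one \cite{OP}. They are constant on affine spaces, on smooth proper rational varieties and on formal power series rings. The map $W(K)\to W(K')$ is injective if $K'/K$ has odd degree or is the function field of a variety with a smooth rational point.

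\section{Generic rational surfaces}

Let $X$ be a surface over a field $K$ of characteristic zero. Its \emph{defect} is the corank of the Kodaira--Spencer map $\operatorname{Der}_\Q(K)\to H^1(X,T_X)$, and $X$ is \emph{generic} if the defect is zero. The defect is unchanged by field extensions and does not increase under blowing down. A family is \emph{complete} if its Kodaira--Spencer map, again taken over $\Q$, is onto. The fiber of a complete family at a point of codimension $j$ has defect at most $j$.

For an \'etale $K$-algebra $A$, let $\Conf_A(S)\subset\Res_{A/K}S$ be the variety of embeddings $p:\Spec A\to S$, and let $X_p$ be the blow-up of $S$ along $p$. If $S$ is generic, or moves in a complete family, then the $X_p$ form a complete family.

\begin{lemma}\label{lem:generic}
1. If $X$ has defect at most one, then $-K_X\cdot C\ge0$ for every rational curve $C\subset\bar X$.\\[3pt]
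2. If $X$ is generic, then $-K_X\cdot C\ge1$ for every such $C$. Over an extension of $K$, the surface $X$ is $\P^1\times\P^1$ or the blow-up of $\P^2$ at points with algebraically independent coordinates.\\[3pt]
3. If $X$ is generic and $-K_X\cdot D=1$, then the stack $M(X,D)$ of genus zero stable maps of class $D$ is a finite scheme. Its geometric points are maps from $\P^1$ that are birational onto their images.
\end{lemma}

\begin{proof}
We may take $K$ algebraically closed. If $X$ has defect at most one and dominates the Hirzebruch surface $\F_b$, then $b\le2$. A one-point blow-up of $\F_0$ or $\F_2$ dominates $\F_1$ or $\F_3$. The lemma is clear for $\F_0$ and $\F_2$, so we may assume that $X$ is an $N$-fold iterated blow-up of $\P^2$.

Such blow-ups are parametrized by a smooth projective $\Q$-variety $B_N$. The tangent space of $B_N$ maps onto $H^1(X,T_X)$, with kernel the tangent space of the $\mathrm{PGL}_3$-orbit. Hence the defect is at least the codimension of any invariant closed $\Q$-subvariety containing the point of $X$. This gives the last assertion of 2. For $\beta\ne0$, let $Z_\beta\subset B_N$ be the closed set where $\beta$ is the class of a genus zero stable map. We must show that $Z_\beta$ has codimension $\ge1$ if $-K_X\cdot\beta=0$, and $\ge2$ if $-K_X\cdot\beta<0$.

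As in \cite{dF}, we specialize to a smooth cubic $\Sigma$. Blowing up points on its successive strict transforms gives a map $\Sigma^N\to B_N$. On these surfaces $\Sigma$ is anticanonical and is not a component of a rational curve. So $-K_X\cdot\beta\ge0$ at any point of $Z_\beta\cap\Sigma^N$. Equality forces $\sO(\beta)|_\Sigma$ to be trivial, which fails at a very general point of $\Sigma^N$. This settles the first case.

In the second case $Z_\beta$ misses $\Sigma^N$. The group $\Pic(\bar B_N)$ is generated by $N$ hyperplane classes and $\binom N2$ exceptional classes. On $\Sigma^N$ these become the hyperplane classes and the diagonals, which are linearly independent. So no nonzero effective divisor misses $\Sigma^N$, and $Z_\beta$ has codimension $\ge2$.

Part 3 follows from 2, since in characteristic zero a rational curve that moves has anticanonical degree at least two.
\end{proof}

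\begin{definition}
A \emph{standard surface} is a hypersurface $S=\{g=0\}\subset P$, smooth or with one node, of one of the following types.\\[3pt]
$(E_8)$ A del Pezzo surface of degree $1$, given as a sextic in $P=\P(1,1,2,3)$.\\[3pt]
$(E_7)$ A del Pezzo surface of degree $2$, given as a quartic in $P=\P(1,1,1,2)$.\\[3pt]
$(D_n)$ A conic bundle $\pi:S\to\P^1$ with reduced fibers and $K_S^2=8-n$, $n\ge4$, in $P=\P(V)$, where $V=\pi_*\sO(-K_S)$.
\end{definition}

Let $h$ be the class of $\sO_P(1)$, so that $h|_S=-K_S$. In type $D_n$ let $\Phi$ be the class of a fiber. Then $\deg V=6-n$ and $S\in|2h+(n-4)\Phi|$.

If $S$ is generic of type $D_n$, then $V$ is balanced. Indeed, let $\sO(b)$ be its smallest summand and $\sigma\subset P$ the corresponding section. Either $\sigma\subset S$ and $b\ge1$, or $2b+n-4=S\cdot\sigma\ge0$. In both cases $H^1(P,\sO(S))=0$, so $S$ follows every deformation of $V$, and $V$ has the generic splitting type. For balanced $V$ and $n\ge5$, the classes $h+(n-4)\Phi$ and $2h+(n-4)\Phi$ are very ample. For $n=4$ they are base point free and embed $P\setminus\sigma$.

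\section{The virtual Welschinger invariant}

A \emph{square root} of a line bundle $L$ is a line bundle $\nu$ with an isomorphism $\nu^2\cong L$. Two square roots differ by a $\mu_2$-torsor; over a field this is a square class. For a perfect complex $\mathcal V$ on a nodal curve $C$, put $\lambda(\mathcal V)=\det R\Gamma(C,\mathcal V)$. We write $\T$ for tangent complexes and set
\[
\kappa(C)=\lambda(\T_C)\otimes\lambda(\sO_C)^{-1}.
\]
Here $\lambda(\T_C)$ is the canonical bundle of the stack of nodal curves. Mumford's isomorphism \cite[Theorem 5.10]{Mum}, \cite{Del} identifies it, over $\Z$, with $\lambda(\sO_C)^{13}(-2\delta)$, where $\delta$ is the boundary. Thus $\kappa$ has the square root $\lambda(\sO_C)^6(-\delta)$. For disconnected curves we take the product over the components.

We consider flat projective families $Y\to B$ whose fibers have at most isolated hypersurface singularities. They are either surfaces, with $H=-K_Y$, or threefolds with a line bundle $H$ such that $-K_Y=2H$. Put
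\[
\Xi=\T_Y-H^{-1}-\sO\quad\text{(surfaces)},\qquad \Xi=\T_Y-H-H^{-1}-\sO\quad\text{(threefolds)}.
\]

\begin{definition}
A \emph{Pin structure} on $Y$ is an isomorphism $\Xi\cong\xi+\xi$ in Deligne's category of virtual bundles \cite{Del}.
\end{definition}

One exists if and only if $[\Xi]\in2K_0(Y)$. It gives a square root of $\det R\Gamma(\Xi\otimes\mathcal F)$ for every flat family of coherent sheaves $\mathcal F$, compatibly with exact sequences. A Pin structure on a threefold restricts to one on any surface in $|H|$.

For a standard surface, write $\eta$ and $\phi$ for the classes of $\sO(h)$ and $\sO(\Phi)$ in $K_0$. The Euler sequences and the relation $(1-\phi)^2=0$ give, modulo $2K_0$,
\begin{equation}\label{eq:Xi}
[\Xi]\equiv\begin{cases}
\eta^{-1}(1-\eta)^4(1-\eta^3)&(E_8),\\
\eta^{-1}(1-\eta)^3(1+\eta+\eta^2)&(E_7),\\
\eta^{-1}(1-\eta)^3+n\eta(1-\eta)(1-\phi)&(D_n).
\end{cases}
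\end{equation}

\begin{lemma}\label{lem:pin}
1. Let $Z$ be finite and flat over $B$ and regularly embedded in the smooth locus of $Y$, with $H|_Z$ and the normal bundle trivial. A Pin structure on $Y$ induces one on the blow-up along $Z$, and the two agree off the exceptional divisor $E$.\\[3pt]
2. Pin structures exist on $\P^2_\Z$, on $K$-rational surfaces, and on standard surfaces over local $\Q$-algebras. In type $D_n$ we assume that there is a section contained in a smooth conic.
\end{lemma}

\begin{proof}
1. The blow-up replaces $H$ by $H-E$. In dimension $d$ it changes $[\T]$ by $[\sO_E(-1)]-d[\sO_E]$, it changes $[H]$ by $-[\sO_E]$, and it changes $[H^{-1}]$ by $[\sO_E(-1)]$. So $\Xi$ changes by $-2\sO_E$.

2. On $\P^2$, with $\eta=[\sO(1)]$, we have $[\Xi]\equiv\eta^{-3}(1-\eta)^4=0$. On a rational surface $S$, the class $[\Xi]-2(1-[K_S])$ has rank zero and trivial determinant. It is therefore a $0$-cycle, of degree $2K_S^2-12$, and $CH_0(S)=\Z$. On a projective surface over a local $\Q$-algebra, any product of three classes $1-[L]$ with $L$ invertible vanishes, because three general very ample divisors do not meet. This leaves only the last term of \eqref{eq:Xi}. It is a multiple of a difference of line bundles of degrees $4$ and $2$ on the smooth conic, hence an even multiple of the class of the section.
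\end{proof}

\begin{proposition}\label{prop:degree}
Let $B$ be a regular $\Q$-scheme and let $Y\to B$ have a Pin structure. Let $M$ be an open and closed substack, of finite type, of the stack of genus zero stable maps of $H$-degree one to the fibers. Assume that $H$ has nonnegative degree on every component of every map in $M$. Then there is a class $\deg M\in H^0(B,\sW)$, additive in $M$ and compatible with base change. If $Y$ is a threefold and $X\in|H|$ is a smooth surface, then $\deg M$ equals the degree, formed on $X$, of the stack of those maps in $M$ that factor through $X$.
\end{proposition}

\begin{proof}
Give $M$ its derived structure $\mathbf M$ \cite{STV}. The tangent complex at $f:C\to Y$ is the cone of $R\Gamma(\T_C)\to R\Gamma(Lf^*\T_Y)$. The sheaf $\mathcal H^1(Lf^*\T_Y)$ is a quotient of $\sO_C$, so it has no $H^1$, and $\mathbf M$ is quasi-smooth over $B$. By the hypothesis, $R\Gamma(C,f^*H^{-1})=0$, and the spaces $H^0(C,f^*H)$ form a bundle $\mathcal E$ of rank two. For threefolds, replace $\mathbf M$ by the derived zero locus of the zero section of $\mathcal E$.

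In both cases $\pi:\mathbf M\to B$ is now proper and quasi-smooth of virtual dimension zero. The determinant of its tangent complex is $\lambda(f^*\Xi)\otimes\kappa^{-1}$, which has a given square root.

Locally on $B$, the stack $\mathbf M$ embeds in the smooth proper Deligne--Mumford stack of stable maps to a projective space, where duality holds \cite{Nir}. Grothendieck's formula identifies $\pi^!\sO_B$ with the determinant of the cotangent complex \cite[Chapter 9, \S7]{GR}; locally this is the self-duality of a Koszul complex. Square roots extend uniquely from the classical truncation, since $\mu_2$ is \'etale. So we have a line bundle $\nu$ with $\nu^2\cong\pi^!\sO_B$. Duality makes $R\pi_*\nu$ a perfect complex with a nondegenerate symmetric pairing, and $\deg M$ is its Witt class. The construction is additive and commutes with base change.

An equation of $X$ gives a section $s$ of $\mathcal E$ whose derived zero locus is the derived stack of maps to $X$. The sections $ts$, $t\in\A^1$, give a class on $B\times\A^1$, and homotopy invariance proves the last assertion.
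\end{proof}

We now compare this degree with Levine's weights. A \emph{nodal immersion} is an unramified map $f$ from a smooth projective curve, birational onto an image that has only ordinary double points. The branches form an \'etale double cover of the scheme of double points. The \emph{mass} $m(f)$ is the corestriction of this cover to the field of definition of $f$. In characteristic $\ne2$ we regard it as a square class.

Let $X$ be a smooth surface with a Pin structure. The two square roots $\det\xi$ and $K_X^{-1}$ of $\det\Xi$ differ by a torsor $c$, which comes from the base because $\bar X$ is simply connected. Let $f:C\to X$ be an unramified map from a nodal curve. Its normal bundle is $N_f=\omega_C\otimes f^*K_X^{-1}$, so Serre duality gives $\lambda(N_f)\cong\lambda(f^*K_X)$, and hence
\begin{equation}\label{eq:kappa}
\lambda(f^*\Xi)\cong\kappa(C).
\end{equation}
Both sides have square roots. Let $u(f)$ be their difference, and put $e(f)=u(f)c^{\chi(\sO_C)}$. If $C=\P^1$ and $N_f=\sO(-1)$, then $f$ is an \'etale point of $\mathbf M$, and it contributes $\pm\Tr\qf{u(f)}$ to the degree, with a universal sign.

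\begin{lemma}\label{lem:node}
Let $C\subset X$ be a stable curve and let $f:\tilde C\to X$ be given by its normalization. Assume that no component of $\tilde C$ has genus one. Then $e(f)=\pm e(C)m(f)$, with a sign depending only on the dual graph $\Gamma$ of $C$, weighted by the genera.
\end{lemma}

\begin{proof}
Let $\rho:\tilde C\to C$ be the normalization, $N$ the scheme of nodes, $\tilde N=\rho^{-1}(N)$ and $\mathcal Q=\rho_*\sO/\sO$. Applying \eqref{eq:kappa} to $\tilde C$ and to $C$ gives
\[
\theta:\kappa(\tilde C)\otimes\kappa(C)^{-1}\cong\det R\Gamma(\Xi\otimes\mathcal Q)\cong\Nm_N(K_X)^{-2}=\Nm_N(\Lambda^2\Omega_C)^{-2}.
\]
The quotient of the two Pin square roots is $\Nm_N(\det\xi)$, which differs from $\Nm_N(K_X)^{-1}$ by $c^{\deg N}$. So $e(f)e(C)$ is the difference between the square root given by $\theta$ and the quotient of Mumford's square roots.

We claim that $\theta$ does not depend on $X$. Its source is an alternating product of the determinants of cohomology of the cones of
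\[
T_{\tilde C}\to L\rho^*\T_C,\qquad \T_C\to\rho_*L\rho^*\T_C,\qquad\sO_C\to\rho_*\sO,
\]
and these cones are supported over $N$. The duality in \eqref{eq:kappa} is Serre duality on $X$ for the sheaf $f_*\sO$, and is natural in that sheaf. Thus $\theta$ is built from exact triangles of complexes supported on $N$ and from local duality for $\mathcal Q$. It is therefore a product of isomorphisms, one for each node, determined by the formal germ of $C\subset X$. Geometrically this germ is always $\{xy=0\}$. The source and target depend only on the germ of $C$, and every automorphism of that germ extends to the plane. This proves the claim. It also shows that $\theta$ is defined over $\Z$, for any family of curves with a chosen set of persistent nodes.

Hence $e(f)e(C)$ is the fiber of a $\mu_2$-torsor on the stack $[\prod_v\bar{\mathcal M}_{g_v,n_v}/\operatorname{Aut}\Gamma]$ over $\Z$. We compute its underlying line bundle. The quotient of Mumford's square roots is $(\det H^0(\mathcal Q))^6\otimes\Nm_{\tilde N}(T_{\tilde C})$, and $(\det H^0(\mathcal Q))^2$ is trivial. At a node, $\Lambda^2\Omega_C$ is the product of the two cotangent lines and the sign line $\varsigma$ of the set of branches. The underlying line bundle is thus $\Nm_N(\varsigma)$, which is also that of the mass. The stack is smooth and proper over $\Z$ with geometrically connected fibers, so its only units are $\pm1$. The two torsors therefore differ by a sign.
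\end{proof}

Call a class $L$ \emph{sufficiently ample} if it is a sum of four very ample classes and $L-K_X$ is ample. The members of $|L|$ then have genus at least two, and the nodal ones form an open set whose complement has codimension $\ge2$. The torsor $e$ is constant on this set; call its value $e(L)$. For any $D\in\Pic X$, choose $L$ such that $L$ and $D+L$ are sufficiently ample, and put
\[
e(D)=e(D+L)e(L),\qquad\varepsilon(D)=c\,e(D).
\]
In a smooth family with a Pin structure these are $\mu_2$-torsors on the base.

Let $f$ be a nodal immersion of class $D$ of a connected curve of genus $\neq1$. Add to it a general member of $|L|$. The new nodes have split branches, so Lemma~\ref{lem:node} gives
\begin{equation}\label{eq:mass}
e(f)=\pm e(D)m(f).
\end{equation}
Taking for $f$ a smooth sufficiently ample curve shows that $e$ is multiplicative up to sign on sufficiently ample classes. Hence $e(D)$ is independent of $L$ up to sign, and $e(D+D')=\pm e(D)e(D')$. All these signs depend only on the intersection numbers of $K_X$ and the classes involved. When we compare two surfaces we use corresponding classes $L$, so that the signs agree.

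\begin{definition}
If $X$ is generic, has a Pin structure, and $-K_X\cdot D=1$, put
\[
w(X,D)=\qf{\varepsilon(D)}\deg M(X,D)\in W(K).
\]
\end{definition}

\begin{proposition}\label{prop:w}
1. The class $w(X,D)$ does not depend on the Pin structure.\\[3pt]
2. If all $f\in M(X,D)$ are nodal immersions, then $w(X,D)=\pm\sum_f\Tr_{K(f)/K}\qf{m(f)}$.\\[3pt]
3. If the blow-up $X^+$ of $X$ at a rational point is generic, then $M(X^+,D)=M(X,D)$ and $w(X^+,D)=\pm w(X,D)$.\\[3pt]
4. In a complete family that has Pin structures over the local rings of codimension one, the generic value of $w$ extends to a section of $\sW$. Its value at $b$ is $w(X_b,D)$ if $X_b$ is generic and there is a Pin structure over the local ring at $b$.\\[3pt]
The signs in 2 and 3 depend only on intersection numbers.
\end{proposition}

\begin{proof}
1. Two Pin structures, with constants $c$ and $c'$, differ on a sheaf $\mathcal F$ by a square class $d(\mathcal F)$ that is multiplicative in exact sequences. If $\mathcal F$ has finite length, then $d(\mathcal F)=(cc')^{\chi(\mathcal F)}$. So for sheaves of rank zero, $d(\mathcal F)(cc')^{\chi(\mathcal F)}$ depends only on $c_1(\mathcal F)$. By definition this is the factor by which $e(c_1(\mathcal F))$ changes. Thus at each point $f$ of the finite scheme $M(X,D)$, the square root changes by the same class $d(f_*\sO)$ as $\varepsilon(D)$ does.

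2. By \eqref{eq:mass}, $u(f)=\pm\varepsilon(D)m(f)$.

3. By Lemma~\ref{lem:generic} no curve of $M(X,D)$ passes through the point. Use the Pin structure of Lemma~\ref{lem:pin}.1, and compute $e(L)$ and $e(D+L)$ on $X^+$ by applying \eqref{eq:mass} to smooth curves that miss the point.

4. By Lemma~\ref{lem:generic}.1, Proposition~\ref{prop:degree} applies over each of the local rings in question, and $\varepsilon(D)$ is a unit there.
\end{proof}

\section{The invariance theorem}

Let $S$ be a surface over an arbitrary field $k$. Let $\Lambda=k$ in characteristic zero, and otherwise let $\Lambda$ be a Cohen ring of $k$. Fix $D\in\Pic S$ with $r=-K_S\cdot D-1\ge1$.

An \'etale subscheme $\fd\subset S$ of degree $r$ is a \emph{nodal configuration} if every genus zero stable map of class $D$ over $\bar k$ whose image contains $\fd$ is a nodal immersion of $\P^1$. These are the points of Levine's open set $\Sym^r(S,D)^0_\delta$. Such a map has normal bundle $\sO(r-1)$. So the fiber over $\fd$ of the evaluation map on $r$-pointed stable maps is finite and \'etale, and we sum over its points to define
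\[
\Wel_{S,D}(\fd)=\sum_f\Tr_{k(f)/k}\qf{m(f)}\in\GW(k).
\]
Levine's definition by Hessians differs from this one by the factor $\qf{-1}^{p_a(D)}$. In characteristic two, we lift $k(f)$ and the double cover $m(f)$ to $\Lambda$ and read the same formula in $\GW(\Frac\Lambda)$.

Since $H^2(S,T_S)=H^2(S,\sO)=0$, the surface $S$ has a projective versal deformation over a power series ring over $\Lambda$, with constant Picard group. A class in $\Pic\bar S$ is \emph{exceptional} if it is the class of a $(-1)$-curve on the geometric generic fiber. An \emph{admissible isomorphism} $\psi:\Pic\bar S\to\Pic\bar S'$ is a Galois equivariant isometry that preserves the canonical class and the set of exceptional classes. For del Pezzo surfaces the last condition is automatic.

\begin{theorem}\label{thm:main}
Let $S$ and $S'$ be geometrically rational surfaces over a field $k$. Let $\psi$ be an admissible isomorphism taking $D\in\Pic S$ to $D'\in\Pic S'$. Let $\fd\subset S$ and $\fd'\subset S'$ be nodal configurations that are isomorphic as $k$-schemes. Then
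\[
\Wel_{S,D}(\fd)=\Wel_{S',D'}(\fd').
\]
\end{theorem}

The induction needs a version in which the points may have any multiplicities and the curves need not be nodal.

\begin{theorem}\label{thm:virtual}
Let $S$ and $S'$ be surfaces over a field $K$ of characteristic zero, with an admissible isomorphism $\psi$. Take $p\in\Conf_A(S)(K)$ and $p'\in\Conf_A(S')(K)$, and extend $\psi$ to the blow-ups $X$ and $X'$. Assume that $X$ and $X'$ are generic and have Pin structures. If $\psi$ takes $D\in\Pic X$ to $D'\in\Pic X'$ and $-K_X\cdot D=1$, then $w(X,D)=w(X',D')$.
\end{theorem}

By Lemma~\ref{lem:generic}.2, over a large algebraically closed field $\psi$ is induced by an isomorphism covering a field automorphism. In particular it preserves sufficiently ample classes and numbers of curves. Let $q(S)$ be the rank of $\Pic\bar S/\Pic S$.

\begin{lemma}\label{lem:reduce}
Take data as in Theorem~\ref{thm:virtual}, but without Pin structures. After an extension of $K$ that is injective on $W$, and possibly a blow-up as in Proposition~\ref{prop:w}.3, we can replace $S,S',A$, without increasing $q(S)$, so that $S$ and $S'$ have general rational points and one of the following holds.\\[3pt]
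i. $S$ is $K$-rational, and $\psi$ is induced by an isomorphism $S\cong S'$.\\[3pt]
ii. $S$ and $S'$ are standard of the same type, $\Pic S$ is generated by $h$ (and $\Phi$), and $\psi$ preserves these classes.
\end{lemma}

\begin{proof}
The $0$-cycle $-K_X\cdot D$ has degree one, so $S$ and $S'$ have rational points after an extension of odd degree. Passing to $K(S\times S')$ gives general rational points whenever we need them. Contract $S$ to a minimal surface, and contract the corresponding curves on $S'$. The surfaces $X$ and $X'$ are still blow-ups along \'etale subschemes, since they contain no smooth rational curve of square $\le-2$.

By \cite{Isk}, $S$ is now a del Pezzo surface of Picard rank one or a conic bundle of Picard rank two. Suppose $K_S^2\ge5$. Being generic and minimal, with a general rational point, $S$ is $\P^2$, a quadratic Weil restriction of $\P^1$, a toric del Pezzo surface of degree $6$, or a del Pezzo surface of degree $5$. Each of these is rational and is the twist of the split surface by the Galois action on its Picard group. This is case i.

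A cubic surface acquires a line over an extension of odd degree. If it had Picard rank one, this lowers $q(S)$, and we start again. A del Pezzo surface of degree $4$ and rank one becomes a conic bundle of type $D_5$ and rank two when we blow up a general point. This surface and all the remaining ones fall under ii. Note that $\psi(\Phi)$ is the class of a conic bundle, being a sum of two $(-1)$-curves that meet once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:virtual}]
We use induction on $q(S)$, for all fields at once, and apply Lemma~\ref{lem:reduce}. Case i is settled by Proposition~\ref{prop:points}, and case ii by Proposition~\ref{prop:surface}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R$ be a power series ring over $\Lambda$ carrying versal deformations of both $(S,\fd)$ and $(S',\fd')$, and let $K=\Frac R$. The evaluation map is proper \cite{AO} and is \'etale over $\fd$. Its fiber over the deformed configuration is therefore finite \'etale over $R$. It consists of nodal immersions, and the masses are \'etale double covers. So the count over $K$ is the image of the lift to $\Lambda$ of the count over $k$. The map $\GW(\Frac\Lambda)\to\GW(K)$ is injective, and in odd characteristic so is $\GW(k)=\GW(\Lambda)\to\GW(\Frac\Lambda)$. We may thus replace $k$ by $K$, where the blow-ups $X$ and $X'$ along $\fd$ and $\fd'$ are generic.

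By Lemma~\ref{lem:generic}.2, none of our curves has a node on $\fd$. Strict transform therefore identifies them, with their masses, with the points of $M(X,D-E)$, where $E$ is the exceptional divisor. The two counts have the same rank. After applying Lemma~\ref{lem:reduce}, Pin structures exist by Lemma~\ref{lem:pin}. The two Witt classes then agree by Proposition~\ref{prop:w}.2 and Theorem~\ref{thm:virtual}.
\end{proof}

\begin{corollary}
In characteristic $\ne2$, suppose that the general configuration is nodal and that $\Wel_{S,D}$ extends to a section of the Grothendieck--Witt sheaf on $\Sym^r(S)^0$, as in \cite{Lev}. Then its value at any $k$-point, nodal or not, depends only on the \'etale algebra $A$ of the $0$-cycle.
\end{corollary}

\begin{proof}
The two pullbacks of the section to $\Conf_A(S)\times\Conf_A(S)$ agree at the generic point by Theorem~\ref{thm:main}, hence everywhere.
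\end{proof}

\section{Moving the points}

\begin{proposition}\label{prop:points}
Let $S$ be as in Lemma~\ref{lem:reduce}, and assume Theorem~\ref{thm:virtual} for smaller values of $q$. Then $w(X_p,D)=w(X_{p'},D)$ for all $p,p'\in\Conf_A(S)(K)$ with generic blow-ups.
\end{proposition}

If $S$ is rational, then Lemma~\ref{lem:pin} and Proposition~\ref{prop:w}.4 make $w$ a section of $\sW$ on the smooth proper rational variety $\Res_{A/K}S$, so it is constant. For the rest of this section $S=\{g=0\}\subset P$ is standard.

We choose a smooth geometrically connected curve $\Gamma\subset S$ that avoids $p$ and $p'$, and a section $\ell$ of $\sO_P(S-h)$. In types $E_8$ and $E_7$, let $\Gamma$ be cut out by a general linear form $x_0$, and let $\ell=x_0^5$ or $x_0^3$. In type $D_n$, let $\Gamma$ be cut out by a general section $\ell$ of $h+(n-4)\Phi$. If $n$ is odd, we require $\Gamma$ to be tangent to the conic through a general rational point $x$ at that point. This is possible by Bertini's theorem, since the class is very ample. Adjoin a variable $z$ of class $h$ to $P$, which in type $D_n$ means passing to $\P(V\oplus\sO)$, and put
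\[
Y=\{g+z\ell=0\}.
\]
Then $-K_Y=2h$ and $S=\{z=0\}\in|h|$. Let $U\subset Y$ be the open set $\{\ell\ne0\}$, from which in type $D_n$ we also remove a general fiber over $\P^1$. Projection to $P$ identifies $U$ with $\A^3$.

\begin{lemma}\label{lem:threefold}
1. In type $D_n$ the threefold $Y$ is smooth. In the other types it has one singular point, which is not on $S$.\\[3pt]
2. The class group of $\bar Y$ is generated by $h$ (and $\Phi$), and $\bar S\cap\bar U$ has no nontrivial \'etale double cover.\\[3pt]
3. $Y$ has a Pin structure.
\end{lemma}

\begin{proof}
1. Away from the center of the projection to $P$, a singular point would lie over $\Gamma$ and satisfy $dg+z\,d\ell=0$. This is impossible: in types $E_8$ and $E_7$ we have $d\ell=0\ne dg$ along $\Gamma$, and in type $D_n$ the two differentials are independent. In types $E_8$ and $E_7$ the center is a point. In type $D_n$ it is a section over $\P^1$, and $Y$ is smooth along it because $\ell$ vanishes on no fiber.

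2. The complement of $U$ consists of the cone over $\Gamma$ and, in type $D_n$, an integral quadric. This gives the class group. The second assertion holds because the classes of the components of $\bar S\setminus\bar U$ are independent in $\Pic\bar S/2$.

3. Formula \eqref{eq:Xi} holds on $Y$, since the new variable cancels the term $-H$. In type $E_8$ the right side is divisible modulo $2$ by $(1-\eta)^3(1-\eta^2)$. This product is zero, as the coordinates of weights $1,1,1,2$ have no common zero on $Y$. In type $E_7$, the class $(1-\eta^{-1})^3$ is that of a fiber of the double cover $Y\to\P^3$. The fiber over a rational branch point with $x_0\ne0$ has twice the class of a smooth point.

In type $D_n$, the first term of \eqref{eq:Xi} is a $0$-cycle of degree $\pm(8-n)$. If $n$ is odd, the second term is congruent to $[\sO_Z(2h)]$, where $Z$ is the plane conic cut out by $\ell$ on the quadric through $x$. By the choice of $\ell$, this conic is a double line. As $\chi(\sO_Z(2h))=5$, the term is twice the class of the line plus a $0$-cycle of degree $3$. So for every $n$, the class $[\Xi]$ is congruent to a $0$-cycle of even degree. Since $Y$ is smooth and rational, $CH_0(Y)=\Z$.
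\end{proof}

Let $Y^\circ$ be the smooth locus of $Y$. For $b\in\Conf_A(Y^\circ)$, let $Y_b$ be the blow-up, with $H=h-E$. Let $M_b$ be the stack of stable maps to $Y_b$ that have the same degrees as $D$ on $h$, on $\Phi$ and on each geometric component of $E$. These maps have $H$-degree one. Call $b$ \emph{bad} if some map in $M_b$ has a component of negative $H$-degree. By properness the bad set is closed.

\begin{lemma}\label{lem:bad}
The bad set has codimension $\ge2$ and contains neither $p$ nor $p'$.
\end{lemma}

\begin{proof}
Work over $\bar K$, and let $m=\dim_KA$. If $b$ lies on $S$, then $X_b\in|H|$, so a curve of negative $H$-degree lies in $X_b$ and has negative anticanonical degree there. By Lemma~\ref{lem:generic}.1, the bad set misses $p$ and $p'$ and meets $S^m$ in codimension $\ge2$.

Suppose that its closure in $(Y^\circ)^m$ contains a prime divisor $Z$. Since $Z$ is Cartier and the diagonals of $S^m$ have codimension two, $Z$ must be disjoint from $S^m$. As $U^m$ is an affine space, $\Pic((Y^\circ)^m)$ is generated by the pullbacks of $h$ (and $\Phi$) from the factors. It therefore injects into $\Pic(S^m)$, and $Z$ is the divisor of a regular function. But $Y$ is normal and projective, so such a function is constant, a contradiction.
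\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:points}]
The bundles $T_Y$ and $\sO(h)$ are trivial on $U$, so the family $Y_b$ has a Pin structure over $\Conf_A(U)$. By Lemma~\ref{lem:bad} and Proposition~\ref{prop:degree}, $\deg M_b$ is a section of $\sW$ outside codimension two in the affine space $\Res_{A/K}U$. Hence $\deg M_p=\deg M_{p'}$. The last assertion of Proposition~\ref{prop:degree} gives
\begin{equation}\label{eq:sum}
\deg M_p=\sum_{D'}\Tr_{K(D')/K}\bigl(\qf{\varepsilon(X_p,D')}\,w(X_p,D')\bigr),
\end{equation}
and similarly for $p'$. The sum is finite. It runs over the Galois orbits of classes $D'$ such that $D'-D$ lies in the orthogonal complement of $\Pic S$ in $\Pic\bar S$, and $K(D')$ is the field of definition.

The class $\varepsilon(X_b,D')$ is a $\mu_2$-torsor on $\Conf_A(S\cap U)$ over $K(D')$. By Lemma~\ref{lem:threefold}.2 it is constant. If $D'\ne D$, then $D'-D$ is a new divisor class on $S$ over $K(D')$, so $q$ drops and $w(X_p,D')=w(X_{p'},D')$ by hypothesis. All terms of \eqref{eq:sum} with $D'\neq D$ thus agree for $p$ and $p'$, and so does the remaining one.
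\end{proof}

\section{Surfaces with a node}

We need a form of the Abramovich--Bertram formula of \cite{BW} without rationality or positivity hypotheses. Let $F$ have characteristic zero. Let $\mathcal X\to\Spec F[[t]]$ be a family of surfaces with regular total space, a section and a Pin structure. Assume that the generic fiber $X$ is a generic surface, and that the special fiber has one node and a minimal resolution of defect at most one.

By the Picard--Lefschetz formula, inertia acts on $\Pic\bar X$ by the reflection $s_\gamma$ in the vanishing cycle $\pm\gamma$. After rescaling $t$, the field of definition of $\gamma$ is $F'=F((\sqrt t))$.

\begin{proposition}\label{prop:nodal}
1. Let $D\in\Pic X$ satisfy $-K_X\cdot D=1$. For suitable signs, the finite sum
\[
w(X,D)+\sum_{j\ge1}\pm\Tr_{F'/F((t))}\bigl(\qf{e(\gamma)^j}\,w(X_{F'},D+j\gamma)\bigr)
\]
is unramified.\\[3pt]
2. If there is a class $C\in\Pic X_{F'}$ with $C\cdot\gamma=1$, then $e(\gamma)=\pm1$ modulo squares in $F'$.
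\end{proposition}

\begin{proof}
1. Every class in $\gamma^\perp$ extends to a line bundle on $\mathcal X$ after an unramified base change. Let $M$ be the stack of stable maps with the same degrees as $D$ on these bundles. Its geometric generic fiber is the union of the $M(\bar X,D+j\gamma)$ for $j\in\Z$. The resolution of the special fiber is crepant, so Lemma~\ref{lem:generic}.1 allows us to apply Proposition~\ref{prop:degree}, and $\deg M$ is unramified. The class $\varepsilon(D)$ is a unit, since it can be computed from smooth families of curves that miss the node. Multiply $\deg M$ by $\qf{\varepsilon(D)}$ and use $\varepsilon(D+j\gamma)=\pm\varepsilon(D)e(\gamma)^j$.

2. The conjugate of $C$ is $C+\gamma$, so $e(\gamma)=\pm e(C)e(C+\gamma)=\pm\Nm_{F'/F((t))}e(C)$. The norm of a unit is a square, and the norm of $\sqrt t$ is $-t$.
\end{proof}

\section{Moving the surface}

Fix a standard type, with Weyl group $G$ and reflection representation $\fh$ over $\Q$. A \emph{marking} of a smooth surface of this type is an isometry of $\Pic\bar S$ with a fixed lattice, preserving $h$ (and $\Phi$). The markings form a $G$-torsor. We write $G_D$ for the stabilizer of a class $D$, and $\fh_T$ for the twist of $\fh$ by a torsor $T$.

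\begin{proposition}\label{prop:surface}
If Theorem~\ref{thm:virtual} holds for $q<\dim\fh$, then it holds for surfaces of this type in case ii of Lemma~\ref{lem:reduce}.
\end{proposition}

We keep this hypothesis throughout the section. We first realize all torsors by a linear family.

\begin{lemma}\label{lem:linear}
There is a family of standard surfaces $S_v$ with smooth points $x_v$, defined over the open subset of $\fh/G$ where at most one pair of roots vanishes. It is nodal where a pair of roots vanishes. Elsewhere it is smooth, and its torsor of markings is given by $\fh\to\fh/G$.
\end{lemma}

\begin{proof}
In types $E_8$ and $E_7$, take the closures of
\[
y^2=x^3+x\sum_{i=0}^3p_is^i+\sum_{i=0}^3q_is^i+s^5,\qquad y^2=x^3+x(p_0+p_1s+s^3)+\sum_{i=0}^4q_is^i.
\]
They are smooth at infinity and have a rational point there. These are the semiuniversal deformations of the simple singularities, so a fiber has the singularities given by the vanishing roots. By \cite{Shi}, the $p_i,q_i$ are basic invariants of $G$ over $\Q$, and $\Q(\fh)$ is the splitting field of the exceptional curves, on which $G$ acts in the standard way.

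In type $D_n$, put $\Pi(s)=\prod(s-v_i^2)$ and $\varpi=\prod v_i$, and take the conic bundle
\[
y^2=sx^2+2\varpi xz-(-1)^n\,\frac{\Pi(s)-\Pi(0)}{s}\,z^2.
\]
Its discriminant is $\pm\Pi(s)$. The components over $s=v_i^2$ are $y=\pm(v_ix+z\prod_{j\ne i}v_j)$, and a node appears when $v_i=\pm v_j$. After rescaling the coordinates by powers of $s$, the fiber at infinity is $x^2=z^2$ for $n$ even and $y^2=z^2$ for $n$ odd, and the total space is smooth along it. Contract one of its two components, and let $x_v$ be the image of that component.
\end{proof}

Fix $K$ and $A$. Let $\sS$ be the stack over $K$ of triples $(S,x,p)$, where $S$ is a standard surface of our type, $x$ is a smooth point, and $p$ is a map from $\Spec A$ to the smooth locus. It is smooth, and the nodal surfaces form a smooth divisor $\sS_0$.

Let $D$ be a class in the fixed lattice, together with multiplicities on $\Spec A$, of anticanonical degree one on the blow-up. A reduction $T$ of the torsor of markings to $G_D$ makes $D$ a class on $X_p$. By Lemma~\ref{lem:pin} and Proposition~\ref{prop:w}.4, we get a section $w_D$ of $\sW$ on the corresponding \'etale cover of $\sS\setminus\sS_0$. (Along the divisor where $x$ lies on a singular conic, we check that the residue vanishes after adjoining a second, generic point of $S$. This extension of the residue field is injective on $W$.)

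Let $w_D(S,x)$ be the value at the constant map $p=x$. If $S$ is generic and $x$ is general, then $w_D$ is constant on $\Res_{A/K}S$, by our hypothesis and Proposition~\ref{prop:points}. So in that case $w_D(S,x)=w(X_p,D)$.

Call $D$ \emph{determined} if, over every extension of $K$, the class $w_D(S,x)$ depends only on $T$. If $G_D\ne G$, then $D$ is determined: deform $(S,x)$ to a generic pair over a power series ring, and apply the hypothesis. For determined $D$ we write $a_D(T)=w_D(S,x)$. Taking $S=S_v$ with $v\in\fh_T$ general shows that $a_D(T)$ is defined for every $T$, and that it is unramified and compatible with specialization when $T$ is unramified.

Let $F[[t,z_1,\dots,z_m]]$ be the base of a versal deformation of an $F$-point of $\sS_0$. Choose the equation $t$ of $\sS_0$ so that the vanishing cycle $\gamma$ is defined by adjoining $\sqrt t$. Over $t\neq0$, the torsor of markings is induced from $\qf{s_\gamma}\times G_\gamma$. Its first component is given by $\sqrt t$, and its second is a torsor $T'$ over $F$.

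\begin{lemma}\label{lem:residue}
Suppose that $D\cdot\gamma=0$, that $T'$ is reduced to $G_\gamma\cap G_D$, and that $D+j\gamma$ is determined for $j\ge1$. Then
\[
w_D+\qf{2,2t}\sum_{j\ge1}\pm a_{D+j\gamma}(T')\in W(F),
\]
with signs that do not depend on the point of $\sS_0$.
\end{lemma}

\begin{proof}
As $G$ is transitive on roots, we may assume that $\gamma$ is the difference of two exceptional classes of the marking. The resolutions of the marked nodal surfaces are then blow-ups of $\P^2$, or of Hirzebruch surfaces of a fixed parity, with one point infinitely near another. Since $\F_b$ deforms to $\F_0$ or $\F_1$, they form a geometrically irreducible family, and its generic member has defect one. Rigidify $\sS$ by projective embeddings, and let $F_0$ be the function field of $\sS_0$. It follows that the splitting field $F_1/F_0$ of $T'$ has group $G_\gamma$, and that $K$ is algebraically closed in $F_1$.

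Proposition~\ref{prop:nodal} applies to the completion $F_0[[t]]$ of $\sS$. We claim that $e(\gamma)=\pm1$. This holds over $F_1((\sqrt t))$ by Proposition~\ref{prop:nodal}.2, so $\pm e(\gamma)$ is given by a character $\chi$ of $G_\gamma$. The group $G_\gamma$ is generated by the reflections in the roots $\gamma'\perp\gamma$. The span of $\gamma$ and $\gamma'$ is primitive, because $(\gamma+\gamma')/2$ would have odd square and canonical degree zero. The Picard lattice is unimodular, so there is a class $C$ with $C\cdot\gamma=1$ and $C\cdot\gamma'=0$. Hence, over the fixed field of $s_{\gamma'}$, the character $\chi$ is the square class of $\pm1$. This constant is a square in $F_1$, hence in $K$. So $\chi(s_{\gamma'})=1$, which proves the claim.

Now $w(X,D+j\gamma)=a_{D+j\gamma}(T')$ comes from the residue field, and the trace form of adjoining $\sqrt t$ is $\qf{2,2t}$. By Proposition~\ref{prop:nodal}.1, the expression in the lemma is unramified along the irreducible nodal divisor. It is also unramified where $t\ne0$. By purity it is constant on each versal deformation.
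\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Here $G_D=G$, so the classes $D+j\gamma$ with $j\ge1$ are determined.

Let $T$ be a $G$-torsor over an extension of $K$, and consider $w_D(S_v,x_v)$ on the vector space $\fh_T$. At the generic point of a root hyperplane the torsor of markings is unramified, so the parameter $t$ of Lemma~\ref{lem:residue} has even valuation. By that lemma $w_D(S_v,x_v)$ is unramified there. It is therefore a constant, which we call $a(T)$. As before, $a(T)$ is unramified and compatible with specialization when $T$ is unramified.

Fix the ambient space $P$, with $V$ balanced in type $D_n$, and a chart $\A^3\subset P$. Let $\mathcal V$ be the affine space of pairs $(g,x)$, where $x\in\A^3$ and $g$ is an equation vanishing at $x$. In types $E_7$ and $E_8$, we require the pure powers of the variables of weight $>1$ to have coefficient one. Outside codimension two in $\mathcal V$, the pair is a standard surface with a smooth point. This is the usual fact that a general singular member of a very ample system has one node. For $D_4$ one adds that being singular somewhere on $\sigma$ has codimension two. Having a double line as a fiber also has codimension two.

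We claim that $w_D(S,x)-a(T_S)$ is unramified on $\mathcal V$, where $T_S$ is the torsor of markings. Only the discriminant needs attention. Over the completion at one of its generic points, write $T_S=(\sqrt t,T')$ as above. Choose a general rational point $v_0$ of $(\gamma^\perp)_{T'}$ and put $v=v_0+\sqrt t\,\gamma$. Then $S_v$ has the torsor $T_S$ and has nodal reduction, and $a(T_S)=w_D(S_v,x_v)$. Lemma~\ref{lem:residue} applies to both $S$ and $S_v$, with the same correction term. This proves the claim.

Thus $w_D(S,x)-a(T_S)$ is constant on $\mathcal V$. The two surfaces of Theorem~\ref{thm:virtual}, with their general points, give $K$-points of $\mathcal V$, and $\psi$ is an isomorphism of their torsors. So their invariants agree.
\end{proof}

\section{Del Pezzo surfaces}

Let $S$ be a del Pezzo surface over any field $k$, and let $\fd$ be a nodal configuration for $D$. The isometries of $\Pic\bar S$ that fix $K_S$ and $D$ form a Weyl group. Let $\mathcal G$ be its product with the symmetric group $\mathfrak S_r$. The Galois action on $\Pic\bar S$ and on $\fd(\bar k)$ is a $\mathcal G$-torsor $T$.

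A \emph{Witt invariant} of $\mathcal G$ is a natural transformation $H^1(-,\mathcal G)\to W$ on fields of characteristic zero. Serre's splitting principle \cite{GMS,GH} says that it is determined by its restrictions to the subgroups generated by commuting reflections. In positive characteristic we evaluate it on the lift of $T$ to $\Lambda$, and compare the result with the lift of $\Wel_{S,D}(\fd)$ in $W(\Frac\Lambda)$.

\begin{theorem}\label{thm:formula}
The Witt class of $\Wel_{S,D}(\fd)$ is $a(T)$, where $a$ is the unique Witt invariant of $\mathcal G$ with the following property. Let $s_1,\dots,s_m\in\mathcal G$ be distinct commuting reflections. On the torsor under $\qf{s_1,\dots,s_m}$ given by square classes $d_1,\dots,d_m$,
\[
a(d_1,\dots,d_m)=\sum_{J\subset\{1,\dots,m\}}n_J\prod_{j\in J}\qf{2,2d_j},
\qquad\text{where}\quad\sum_{J\cap I=\emptyset}2^{|J|}n_J=W_I\ \text{ for all }I.
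\]
Here the $n_J$ are integers, and $W_I$ is the Welschinger number of $D$ for a real del Pezzo surface with real points and a real configuration on which conjugation acts by $\prod_{i\in I}s_i$.
\end{theorem}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, we pass to a generic surface with a rational point. By Proposition~\ref{prop:w}.3 we may blow up general points until it has type $E_8$. By Theorem~\ref{thm:virtual}, every class $C$ of anticanonical degree one on the $r$-fold blow-up is determined. So $a_C$ is a Witt invariant of the stabilizer of $C$ in $W(E_8)\times\mathfrak S_r$. By Proposition~\ref{prop:w}.2, the count is given by $a=\pm a_{D-E}$, with a sign depending only on the lattice and $D$.

Let $s_1,\dots,s_m$ fix $C$, let $\gamma$ be the root of $s_1$, and let $F=\Q(d_2,\dots,d_m)$ with the $d_i$ independent variables. We claim that, for suitable signs,
\begin{equation}\label{eq:AB}
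a_C(t,d_2,\dots,d_m)+\qf{2,2t}\sum_{j\ge1}\pm a_{C+j\gamma}(1,d_2,\dots,d_m)
\end{equation}
is unramified at $t=0$. If $s_1\in W(E_8)$, this is Lemma~\ref{lem:residue}. If $s_1$ exchanges two points, we take a generic surface with the other points blown up, over an extension of $F$ that is injective on $W$. We choose generic local coordinates $y_1,y_2$ at a generic point and blow up the ideal $(y_1^2-t,y_2)$. This family has a Pin structure by Lemma~\ref{lem:pin}. Both parts of Proposition~\ref{prop:nodal} apply to it, and give the claim.

A Witt invariant of a square class $t$ has the form $\alpha+\qf t\beta$ \cite[\S27]{GMS}. So \eqref{eq:AB} is independent of $t$. Compare $t=d_1$ with $t=1$, and note that $\qf{2,2}=2$. By induction on $m$, the invariant $a_C$ is a combination of the products $\prod_{j\in J}\qf{2,2d_j}$, and the coefficients are integer combinations of the values $a_{C'}(1)\in W(\Q)$ on the trivial torsor.

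We show that these values are integers. Let $l$ be a prime, let $R$ be the local ring of $\A^{2N}_\Z$ at the generic point of its fiber over $l$, with $N=8+r$, and let $X$ be the blow-up of $\P^2_R$ at the $N$ tautological points. To control the special fiber, specialize further to very general points of a smooth cubic $\Sigma$ in characteristic $l$. As in Lemma~\ref{lem:generic}, all rational curves then have positive anticanonical degree. Those of class $C'$ meet $\Sigma$ only at the point determined by $\sO(C')|_\Sigma$, so they cannot form a complete family that covers the surface.

By semicontinuity, $M(X,C')$ is a finite $R$-scheme of birational maps from smooth curves. Its virtual dimension is zero, so it is a flat local complete intersection. Lemma~\ref{lem:pin} gives a Pin structure over $R$, and the construction of Proposition~\ref{prop:degree} gives a nondegenerate symmetric bilinear form over $R$. The class $\varepsilon(C')$ is a unit, being computed from smooth curves over $R$. The residue field of $R$ is purely transcendental over $\F_l$, so $a_{C'}(1)$ has zero residue at $l$. This holds for all $l$, including $2$, and the kernel of $W(\Q)\to\bigoplus_lW(\F_l)$ is $\Z$. Thus the $n_J$ are integers.

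Finally, Lemma~\ref{lem:linear} realizes every involution in $\mathcal G$ by a real surface with real points. A small deformation, with a general real configuration, has generic blow-up. This configuration is nodal, because the generic deformation of $\fd$ is. So the signature of $a$ on the involution is the Welschinger number. The form $\qf{2,2d}$ has signature $2$ for $d>0$ and $0$ for $d<0$, which gives the stated equations. They determine the $n_J$, and the splitting principle gives the uniqueness of $a$.
\end{proof}

\end{document}
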